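\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\OU}{L_{\mathrm{OU}}}
\newcommand{\jj}{\mathsf j}
\newcommand{\jb}{\bar{\mathsf j}}
\newcommand{\av}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Weak KPZ universality]{Weak KPZ universality for arbitrary local perturbations of symmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We take a finite-range symmetric exclusion process on $\mathbb Z$ and add to its generator $\delta$ times an arbitrary local, translation-invariant, particle-conserving term. We prove that as $\delta\to0$ the height function converges locally uniformly to the solution of the KPZ equation, at every density where the flux has nonzero curvature. Nothing is assumed about invariant measures, duality or monotonicity of the perturbed system, and the initial data may be deterministic. The proof constructs, by induction on scales, an observable that solves a linear stochastic heat equation up to errors that are negligible pathwise.
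\end{abstract}

\maketitle

\section{Introduction}

The Kardar-Parisi-Zhang equation on the line is
\begin{equation}\label{kpz}\tag{KPZ}
\partial_tH=\tfrac D2\partial_x^2H+\tfrac{\gamma D}2(\partial_xH)^2+\sqrt{D\chi}\,\xi ,
\end{equation}
where $\xi$ is a space-time white noise, $D,\chi>0$ and $\gamma\ne0$. It is given a meaning by asking that $\mathcal U=e^{\gamma H}$ be the It\^o solution of the multiplicative stochastic heat equation
\begin{equation}\label{she}\tag{mSHE}
\partial_t\mathcal U=\tfrac D2\partial_x^2\mathcal U+\gamma\sqrt{D\chi}\,\mathcal U\xi .
\end{equation}
The \textit{weak KPZ universality conjecture} predicts that \eqref{kpz} describes any one-dimensional interface with local dynamics that is driven slightly out of equilibrium, whatever the form of the drive.

Parekh \cite{Par24}, building on Tsai \cite{Ts24}, showed that convergence to \eqref{she} can be read off from finitely many moments, even for very irregular models. See \cite{Par25,DHP26} for later work in this direction. As he points out, this approach needs the model to be \textit{linear in its initial data}, and it gives only a weak topology. Growth models are rarely linear. The weakly asymmetric simple exclusion process is linearized by an exact identity of G\"artner \cite{Gar88}, which is the basis of the theorem of Bertini and Giacomin \cite{BG97}, but a generic change of the rates destroys that identity. Here we show that an approximate linearization survives \textit{every} local perturbation of symmetric exclusion, and we deduce the conjecture for this class.

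We first describe the model. Fix $R\in\mathbb N$, a density $\rho\in(0,1)$, and rates $q(1)>0$ and $q(2),\dots,q(R)\ge0$. Configurations are elements $\eta\in\{0,1\}^{\mathbb Z}$, and $\tau$ is the shift, $(\tau\eta)(x)=\eta(x+1)$. For a permutation $\sigma$ of $\{0,\dots,R\}$, the \textit{move} $(y,\sigma)$ permutes the contents of the sites $y,\dots,y+R$ according to $\sigma$. We write $\partial_{y,\sigma}f$ for the resulting change in a function $f$. The generator is
\[
L=L_0+\delta L_1,\qquad L_1f(\eta)=\sum_{y,\sigma}g_\sigma(\tau^y\eta)\,\partial_{y,\sigma}f(\eta),
\]
where $L_0$ exchanges the contents of $y$ and $y+z$ at rate $q(z)$. The $g_\sigma$ are \textbf{arbitrary} real functions of $\eta|_{[-R,2R]}$, subject only to the total rates being nonnegative. They may depend on $\delta$, provided that they converge as $\delta\to0$.

Put $\zeta=\eta-\rho$. The height function satisfies $h(x+1)-h(x)=\zeta(x)$, and the move $(y,\sigma)$ changes $h(x)$ only for $y<x\le y+R$. The operators
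\[
\nabla=\tau-1,\qquad \Delta=\sum_{z=1}^Rq(z)(\tau^z+\tau^{-z}-2)
\]
act both on functions of $x$ and on functions of $h$. One has $L_0h=\Delta h$. Let $\jj:=L_1h(0)$, a local function of $\eta$, and let $\mathbb E_\rho$ be the Bernoulli product expectation. Set
\[
N=\delta^{-2},\quad D=2\sum_zz^2q(z),\quad \chi=\rho(1-\rho),\quad J(\rho)=\lim_{\delta\to0}\mathbb E_\rho[\jj],\quad \gamma=J''(\rho)/D .
\]
We assume throughout that $J''(\rho)\neq0$. Finally, let $A(h)$ be the smallest $A\ge1$ such that $|h(x)-h(y)|\le A|x-y|^{1/2}$ for $x,y\in[-N,N]$.

\begin{prop}[Approximate Cole-Hopf transform]\label{CH}
There is $\kappa>0$ such that the following holds for small $\delta$. There are numbers
\[
\theta=(\gamma+o(1))\delta,\qquad v=(J'(\rho)+o(1))\delta,\qquad c=(J(\rho)+o(1))\delta,
\]
a probability vector $w$ on $[-\sqrt N,\sqrt N]$, and a function $Y$ of $h|_{[-N,N]}$. With $Z=\exp(\theta\sum_xw(x)h(x))$, they satisfy the following whenever $A(\tau^xh)\le N^\kappa$ for all $x$.
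\begin{enumerate}
\item $|Y-Z|\le N^{-0.29}Z$.
\item $|\partial_{y,\sigma}(Y-Z)|\le K(y)Z$, where $K$ is deterministic and $\sum_yK(y)\le N^{-0.74}$.
\item For some functions $b_1=O(N^{-0.29})$, $b_2=O(N^{-1.28})$, $b_3=O(N^{-2.03})$ of $h$,
\[
LY=(\Delta+v\nabla+\theta c)Y+\Delta(b_1Y)+\nabla(b_2Y)+b_3Y .
\]
\end{enumerate}
\end{prop}

The exponents are not optimized. What matters is that $b_1$, $Nb_2$ and $N^2b_3$ are small. The proposition is deterministic, so it can be applied without knowing anything about the law of the process. It leads to our main result.

\begin{thm}[Weak KPZ universality]\label{main}
Suppose that the initial heights $h_0=h_0^\delta$ are deterministic, that $\delta h_0(\lfloor Nx\rfloor)$ converges locally uniformly to a continuous function $H_0(x)$, and that for $|x|,|y|\le N^4$,
\begin{equation}\label{init}
|h_0(x)|\le C(\delta^{-1}+\delta|x|),\qquad |h_0(x)-h_0(y)|\le C\big(\sqrt{|x-y|\log N}+\delta|x-y|\big).
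\end{equation}
Then, with $v$ and $c$ as in Proposition \ref{CH}, the process
\[
\delta\big[h_{N^2t}(\lfloor Nx-vN^2t\rfloor)-cN^2t\big],\qquad t\ge0,\ x\in\mathbb R,
\]
converges in law as $\delta\to0$ to the solution of \eqref{kpz} started from $H_0$. The topology is that of uniform convergence on compact sets.
\end{thm}

Random initial data are covered by conditioning. In particular Bernoulli initial data give the stationary solution of \eqref{kpz}, although the Bernoulli measure is in general not invariant for $L$. A basic example is the nearest-neighbor model in which particles jump right and left at rates $\frac12+\delta g_\pm$, for any local functions $g_\pm$ of the surrounding configuration. Its flux $J$ can be any polynomial vanishing at $0$ and $1$. Collective moves of several particles are also allowed. By \cite{Wu23}, a subsequent large-time limit gives the KPZ fixed point.

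Let us compare with earlier work, and explain why the established methods are hard to apply here. Dembo and Tsai \cite{DT16} treated weakly asymmetric exclusion with jumps of length at most three, and Yang \cite{Yan23} treated longer jumps. In these models the rates do not depend on the configuration, and the Bernoulli measures are invariant. The theory of energy solutions \cite{GJ14,GP18} covers many particle systems, but it starts from an explicit invariant measure. Regularity structures give universality for continuum equations on a circle \cite{HQ18,HX19}, and have been applied to the simple exclusion process itself \cite{HMW25}. Growth driven by small independent noise is treated in \cite{AC24}. The closest result is that of Yang \cite{Yan24}, who obtained \eqref{kpz} for exclusion processes with neither duality nor explicit invariant measures. There the configuration-dependent part of the rates is of smaller order than the constant asymmetry which produces the nonlinearity. As far as we know, Theorem \ref{main} is the first result for particle systems that allows a general perturbation at the order $\delta$ itself.

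The difficulty is one of precision. The naive transform $e^{\gamma\delta h}$ satisfies a heat equation with an extra potential $N^{-1}F(\tau^x\eta)$, where $F$ is a local function of order one. Over times of order $N^2$, one therefore needs the average of $F$ with an error $o(\delta^2)$. But the perturbation changes the local statistics already at order $\delta$, in a way that is not explicit. Replacing $F$ by its Bernoulli average is thus far too crude, and so is a Girsanov comparison with $L_0$, which works only on space-time volumes up to $N$.

Our proof combines several familiar ideas. Adding correctors to an observable is the perturbed test function method of homogenization. The induction on scales, with a few relevant parameters tuned by hand, follows the renormalization group approach to SPDEs of Kupiainen \cite{Kup16} and Duch \cite{Duc21}. The first scales use a comparison of stirring particles with independent ones, as in \cite{FPSV91}. The quadratic term removed in Section \ref{top} is a discrete relative of the one studied by Funaki and Quastel \cite{FQ15}. The new point is a deterministic induction for the generator of the particle system, in which the Boltzmann-Gibbs principle at one scale controls the perturbation at the next.

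The result has limitations. The unperturbed dynamics must be symmetric exclusion, so general reversible lattice gases are not covered. The initial data must have nearly constant density, which excludes step data. The constants $v$ and $c$ come from a finite algorithm, and we identify only their leading terms.
\\
\\
\textbf{Outline.} Proposition \ref{CH} is proved in Section \ref{s2}, and Theorem \ref{main} in Section \ref{s3}.

\section{Proof of Proposition \ref{CH}}\label{s2}

\subsection{Elementary discussion}
This subsection is only motivation. The average $u_r$ of $\zeta$ over $r$ sites has size $r^{-1/2}$. Running $L_0$ for a time $r^2$ turns a local function into $a_0+a_1u_r+a_2u_r^2+O(r^{-3/2})$. The three coefficients can be cancelled by the choice of $c$, $v$ and $\theta$. The remainder is $o(1/N)$ once $r\gg N^{2/3}$.

We must use $L$ instead of $L_0$. On an observable of size one that varies on scale $r$, the operator $\delta L_1$ produces $\delta r^{-1/2}$ times a spatial average of $\jj$. During a time $r^2$ this has an effect $\delta r^{3/2}$, which is small only for $r\ll N^{1/3}$. However, $\jj$ is itself a local function. If the expansion is already known at scale $r$, then in a moving frame we may replace $\jj$ by a term of size $r^{-1}$. The effect drops to $\delta r^{1/2}$, which is small for all $r\ll N$. This lets us pass to a slightly larger scale and repeat.

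\subsection{Monomials and the generator}
We write $a\prec b$ if $|a|\le N^{o(1)}b$, uniformly over all terms of the sums under consideration. Every construction below consists of a bounded number of operations, so such losses do not accumulate. Transition kernels at time $t$ are cut off smoothly at distance $(1+\sqrt t)\log^2N$, and Taylor series are stopped at a high fixed order. The resulting errors are $O(N^{-20})$ in the sense of the remainder in Definition \ref{equiv}, and we omit them.

Set $\ell=N^{1/1000}$, $M=N^{10^{-8}}$ and $k_0=24000$. For integers $k$ let
\[
r_k=\ell M^k,\qquad \e_k=\delta r_k^{1/2},\qquad \lambda_k=M^2(\ell\e_k+r_k^{-1/2}).
\]
Define $k_1,m,n$ by $r_{k_1}=\ell^2$, $r_m=N^{1/2}$, $r_n=N^{9/10}$. We use only the \textit{levels} $-k_0\le k\le n$. For these,
\[
r_k\ge\ell^{3/4},\qquad \e_k\le\ell^{-50},\qquad \lambda_k\le M^{-10},\qquad M^{100}\le\ell .
\]

Write $\zeta(\phi)=\sum_x\phi(x)\zeta(x)$, and similarly $h(\phi)$. Put $\zeta_B=\prod_{x\in B}\zeta(x)$ and $\av wF=\sum_yw(y)\tau^yF$. A \textit{local function} is a uniformly bounded function of $\eta$ on a fixed finite window. It is \textit{centered} if $\mathbb E_\rho F=0$.

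\begin{defn}
A \textit{weight of level $k$} is a function $w$ on $\mathbb Z$, supported in an interval of length $\prec r_k$, with $\nabla^pw\prec r_k^{-1-p}$ for each $p\ge0$. Then $r_k^{1/2}\zeta(w)$ is a \textit{field of level $k$}. For $k\ge m$, fix a probability vector $w_k$ on $[-r_k,r_k]$ which is a weight of level $k$. The \textit{exponential of level $k$} is $Z_k=e^{\theta h(w_k)}$, where $\theta=O(\delta)$ is a parameter.

A \textit{monomial} is a product of $\zeta_B$, some fields, and at most one exponential. Both $|B|$ and the number of fields are bounded as $\delta\to0$, and all factors are supported within distance $\prec r_n$ of the origin. Its \textit{depth} is the lowest level of its fields and exponential, or $n$ if there are none. It is \textit{smooth} if $B=\emptyset$. The symbol $O_k(a)$ denotes a linear combination of smooth monomials of depth at least $k$ whose coefficients have absolute sum $\prec a$.
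\end{defn}

Let $\bar Z=e^{\theta h(0)}$ in formulas with exponentials, and $\bar Z=1$ otherwise. Bounds involving exponentials are claimed only when $A=A(h)\le N^{1/100}$. Summation by parts shows that a field is $\prec A$, so a monomial is $\prec A^C\bar Z$.

Given bounded parameters $c_0,c_1$, let $\jb=\jj-c_0-c_1\zeta(0)$. The generator in the moving frame is
\[
\cL f=Lf-\delta c_0\,\tfrac{d}{da}\big|_{a=0}f(h+a)-\delta c_1\nabla f .
\]
We work modulo the range of $\cL$, keeping track of the size of the corrector. Put $\Pi_k=\ell^{\max(-k,0)/4}$. Let $\pi_k=\ell^{-2}\Pi_k$ for $k\le k_1$, and $\pi_k=r_k^{-1}$ for $k\ge k_1$.

\begin{defn}\label{equiv}
The \textit{price} of a monomial of depth $k$ is $\pi_k$ if it is smooth, and $\pi_{\min(k,k_1)}$ otherwise. We say that \textit{$f\equiv g$ at cost $a$} if
\[
f-g=\cL U+E,\qquad U=\sum_i\alpha_iG_i,\qquad \sum_i|\alpha_i|\,\mathrm{price}(G_i)\prec a,\qquad E\prec aN^{-5}A^C\bar Z,
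\]
where the $G_i$ are nonconstant monomials. We call $U$ the \textit{corrector}.
\end{defn}

Costs are subadditive. Three bookkeeping facts will be visible in each construction. Either all monomials in an identity contain an exponential, or none does. A construction that ends at level $k$ enlarges supports by $\prec r_k$, and introduces no level above $k$ that was not already present. Its corrector introduces fields of new levels only below $k$.

We regard a polynomial in fields as an expression in real variables $\zeta(x)$, and we take Wick products with respect to independent $\mathcal N(0,\chi)$ variables. Conversion between ordinary and Wick monomials has coefficients $\prec1$. Let $p_t$ be the kernel of $e^{t\Delta}$. The Ornstein-Uhlenbeck semigroup and its generator are
\[
S_t\,\wick{\textstyle\prod_i\zeta(\phi_i)}=\wick{\textstyle\prod_i\zeta(p_t*\phi_i)},\qquad
\OU=\sum_x\Delta\zeta(x)\partial_{\zeta(x)}-\chi\sum_{x,y}\Delta(x,y)\partial_{\zeta(x)}\partial_{\zeta(y)} .
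\]
We set $\OU(PZ_k)=(\OU P)Z_k$.

\begin{lem}\label{gen}
Let $G$ be a smooth monomial of depth at least $k$. Below, $G'$ denotes monomials of the same kind, and $w$ denotes weights of level at least $k$.
\begin{enumerate}
\item $\OU G=O_k(r_k^{-2})$, and $(\cL-\OU)G$ is a combination, with total coefficient $\prec1$, of terms
\[
\delta r_k^{-1/2}\av w\jb G',\qquad r_k^{-2}\av wFG',\qquad r_k^{-2}(\e_k+r_k^{-1/2})G',
\]
with $F$ local and centered. If $G$ has no exponential, then the weights paired with $\jb$ sum to zero.
\item $\nabla G=O_k(r_k^{-1})$. Also $\partial_{y,\sigma}G$ is a combination of terms $(\tau^yF)G'$ with $F$ local. The total coefficient is $\prec r_k^{-3/2}$ for each $y$, and $\prec r_k^{-1/2}$ after summing over $y$.
\item If $G=Z_k$, then $\cL G$ is $\e_k$ times a combination of $\delta r_k^{-1/2}\av w\jb G'$, $r_k^{-2}\av wFG'$ and $r_k^{-2}G'$, and the bounds in (2) gain a factor $\e_k$.
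\end{enumerate}
\end{lem}

\begin{proof}
Write $G=\Phi(h(\psi_1),\dots,h(\psi_d))$. For a field of level $l$, the function $\psi_i$ is $r_l^{-1/2}$ times a weight with sum zero. For the exponential, $\psi_i=\theta w_l$ has the same form with an extra factor $\e_l$, but its sum is $\theta$. The partial derivatives of $\Phi$ are monomials $G'$. A move at $y$ adds $\sum_{x=1}^R\psi_i(y+x)\partial_{y,\sigma}h(y+x)$ to $h(\psi_i)$. The shift adds $\zeta(\psi_i)=O_k(r_k^{-1})$. Taylor's formula gives (2).

The first-order terms of $\cL G$ are $\sum_i\partial_i\Phi\cdot[h(\Delta\psi_i)+\delta\av{\psi_i}\jb]$. For fields, $h(\Delta\psi_i)$ gives the first-order part of $\OU$. For the exponential it is $O_k(\e_kr_k^{-2})$. A term of order $p\ge2$ in $LG$ has the form $r_k^{1-3p/2}\av wFG'$ with $F$ local, and we split $F$ into its mean and its centered part. The means for $p=2$, with two fields and the rates of $L_0$, give exactly the second-order part of $\OU$, because $\mathbb E_\rho(\eta(z)-\eta(0))^2=2\chi$. The remaining means are $\prec\delta r_k^{-3/2}$ when the exponential is differentiated, $\prec\delta r_k^{-2}$ when they come from $L_1$, and $\prec r_k^{-7/2}$ when $p\ge3$. The higher terms of $\delta c_1\nabla G$ are $O_k(\delta r_k^{-2})$. This proves (1). In (3), every term contains a factor $\theta w_k$.
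\end{proof}

By (2), a corrector of cost $a$ that involves only levels at most $k$ satisfies
\begin{equation}\label{size}
U\prec a(r_k+\ell^2)A^C\bar Z,\qquad \sum_{y,\sigma}\sup_h\frac{|\partial_{y,\sigma}U|}{A^C\bar Z}\prec a(r_k^{1/2}+\ell^2).
\end{equation}
We will also use the product rule
\begin{equation}\label{prod}
\begin{gathered}
(\cL U)G=\cL(UG)-U\cL G-\Gamma(U,G),\\
\Gamma(U,G)=\sum_{y,\sigma}\mathrm{rate}(y,\sigma)\,\partial_{y,\sigma}U\,\partial_{y,\sigma}G-\delta c_1\nabla U\,\nabla G .
\end{gathered}
\end{equation}
The statement that we carry through the scales is
\begin{equation}\tag{$\mathrm B_k$}
(\cL-\OU)G\equiv O_k(\lambda_kr_k^{-2})\ \text{ at cost }\pi_k,\ \text{ for all smooth $G$ of depth at least $k$.}
\end{equation}

\begin{lem}[One step]\label{step}
Assume $(\mathrm B_k)$, with $k<n$. Let $G=PZ$ be smooth of depth at least $k$, where $P$ is a product of fields and $Z$ is an exponential or $1$. Put $Z'=Z_{k+1}$ if $Z=Z_k$, and $Z'=Z$ otherwise. Then
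\[
G\equiv(S_{r_{k+1}^2}P)Z'+O_{k+1}(M^2\lambda_k)=O_{k+1}(1)\qquad\text{at cost }r_{k+1}^2\pi_k .
\]
For $k\ge0$ the cost is at most $M^2r_k$.
\end{lem}

\begin{proof}
Summation by parts and a partition of unity give $\theta h(w_k-w_{k+1})=O_k(M\e_k)$. Hence $Z=Z'(1+O_k(M\e_k))$. Let $T=r_{k+1}^2$ and $U=Z'\int_0^TS_tP\,dt$. Since $p_t*\phi$ is an average of translates of $\phi$, we have $U=O_k(T)$. By $(\mathrm B_k)$,
\[
PZ'=(S_TP)Z'-\cL U+(\cL-\OU)U\equiv(S_TP)Z'+O_k(M^2\lambda_k)
\]
at cost $T\pi_k$. Convolution with $p_T$ turns a field of level $k$ into $M^{-1/2}$ times a field of level $k+1$, and preserves higher levels. So $S_TP=O_{k+1}(1)$. Now apply the same step to the errors. Each round gains $M^2\lambda_k\le M^{-8}$, so after boundedly many rounds what is left can be put into the remainder $E$.
\end{proof}

Let $\cP_k(a)$ be the class of polynomials $O_k(a)$ in fields of level exactly $k$, supported within distance $\prec r_k$ of the origin. Let $\mu_p(P)$ be the coefficient of $u^p$ in the mean of $P$ under independent $\mathcal N(u,\chi)$ variables. It is invariant under translations and under $S_t$. For $P\in\cP_k(a)$,
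\begin{equation}\label{decay}
\mu_p(P)\prec ar_k^{p/2},\qquad S_{r_{k+1}^2}P\in\cP_{k+1}\Big(\sum_{p=0}^2|\mu_p(P)|r_{k+1}^{-p/2}+M^{-3/2}a\Big).
\end{equation}
Indeed, with $T=r_{k+1}^2$, Wick monomials of degree at least three gain $M^{-3/2}$. In the others, use $\zeta(p_T*\phi)=(\sum\phi)\zeta(p_T)+O_{k+1}(M^{-3/2})$, which leaves $\sum_{p\le2}\mu_p(P)\wick{\zeta(p_T)^p}$.

\subsection{The first scales}
This is the only place where we use more about $L_0$ than $L_0h=\Delta h$ and the invariance of $\mathbb E_\rho$. For $f=\sum_Bf_B\zeta_B$ of bounded degree, let $\|f\|_1=\sum_B|f_B|$. In bounded degree this norm is submultiplicative up to constants.

\begin{lem}\label{stir}
For $|B|$ bounded and $t\le N$,
\[
\Big\|e^{tL_0}\zeta_B-\prod_{x\in B}(p_t*\zeta)(x)\Big\|_1+\sum_{y,\sigma}\|\partial_{y,\sigma}e^{tL_0}\zeta_B\|_1\prec(1+t)^{-1/2}.
\]
\end{lem}

\begin{proof}
The two functions in the first term are the means of $\prod_i\zeta(X^i_t)$, for labelled stirring particles and for independent walks started from $B$. At a tuple of distinct sites, the two generators differ on a function $\varphi$ by
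\[
\sum_{i<j}q(|x_i-x_j|)\big[\varphi(x_j,x_i)-\varphi(x_i,x_i)-\varphi(x_j,x_j)+\varphi(x_i,x_j)\big],
\]
where only the coordinates $i,j$ are shown. This is a mixed second difference. If $\varphi$ is the independent semigroup at time $t-s$ applied to a function bounded by one, then it is $O((1+t-s)^{-1})$. The difference of two stirring particles is a walk on $\mathbb Z\setminus\{0\}$ with symmetric finite-range rates, bounded below between consecutive sites. By Nash's inequality it lies in $[-R,R]$ at time $s$ with probability $O((1+s)^{-1/2})$. Duhamel's formula bounds the total variation distance of the two laws by $C(1+t)^{-1/2}\log(2+t)$. This bounds the first term.

Each $\zeta_{B'}$ is changed by boundedly many moves. So in the second term we may replace $e^{tL_0}\zeta_B$ by the product, and then use $\sum_x|\nabla p_t(x)|\le C(1+t)^{-1/2}$.
\end{proof}

Let $k\le k_1$, $r=r_k$ and $U_B=\int_0^{r^2}e^{tL_0}\zeta_B\,dt$. Then $\|U_B\|_1\le r^2$ and $\|(\cL-L_0)U_B\|_1\prec\delta r^2$. By Lemma \ref{stir},
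\begin{equation}\label{first}
\zeta_B=\prod_{x\in B}(p_{r^2}*\zeta)(x)-\cL U_B+f',\qquad \|f'\|_1\prec r^{-1},\qquad\sum_{y,\sigma}\|\partial_{y,\sigma}U_B\|_1\prec r .
\end{equation}

\begin{lem}\label{micro}
Let $k\le k_1$, and put $|f|_k=|f_\emptyset|+r_k^{-1/2}\|f\|_1$. If $G$ is smooth of depth at least $k+1$, then $fG\equiv O_k(|f|_k)$ at cost $\ell^{-2}\Pi_{k+1}r_k^{5/2}|f|_k$.
\end{lem}

\begin{proof}
The term $f_\emptyset G$ needs no work. For $B\ne\emptyset$, multiply \eqref{first} by $G$ and use \eqref{prod}. The corrector $U_BG$ costs $\ell^{-2}\Pi_{k+1}r^2$, and the product term is $O_k(r^{-1/2})$. We claim that $f'G$, $U_B\cL G$ and $\Gamma(U_B,G)$ are sums of terms $f''G'$, with $G'$ smooth of depth at least $k+1$ and
\[
\textstyle\sum|f''|_k\prec M^{-1}r^{-1/2}=M^{-1}|\zeta_B|_k .
\]
This is clear for $f'G$. For $\Gamma$, Lemma \ref{gen}(2) and \eqref{first} give the bound $r(Mr)^{-3/2}+\delta r$. In $U_B\cL G$, the terms with $\jb$ contribute $\delta r^{3/2}$. The others are $(Mr)^{-2}$ times $U_BG'$ or $U_B\av wFG'$. Now $U_B$ has no constant term. The constant term of $\zeta_{B'}\av wF$ for $B'\neq\emptyset$ is $\prec r^{-1}$, since the window of $\tau^yF$ must meet $B'$. So these terms contribute $M^{-2}r^{-1/2}$, and the claim follows. Iterating boundedly many times proves the lemma.
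\end{proof}

Lemma \ref{micro} ends one level below the depth of $G$. The negative levels and the penalties $\Pi_k$ are there to absorb this loss.

\begin{lem}\label{base}
$(\mathrm B_k)$ holds for $-k_0<k\le k_1$. Moreover, if $k\ge0$ and $(\mathrm B_l)$ holds for $-k_0<l<k$, then
\begin{equation}\label{any}
\text{every monomial of depth $i$ is }\equiv O_k(1)\text{ at cost }M^2r_k\Pi_i .
\end{equation}
\end{lem}

\begin{proof}
We use induction on $k$. Smooth monomials of depth at least $k-1$ are $\equiv O_k(1)$ at cost $r_k^2\pi_{k-1}$. For $k-1>-k_0$ this is Lemma \ref{step}. For $k-1=-k_0$ the cost exceeds $N^5$, so the whole monomial can go into the remainder.

If $F$ is centered, then $|\av wF|_{k-1}\prec r_{k-1}^{-1/2}$. The same bound holds for $\delta r_k^{3/2}\av w\jb$. Apply Lemma \ref{micro} at level $k-1$ to the terms of Lemma \ref{gen}(1), and then pass to level $k$. This gives $O_k(\lambda_kr_k^{-2})$ at cost $\pi_k+r_{k-1}^{-1/2}\pi_{k-1}$, which is at most $2\pi_k$ because $\ell^{-3/8}\ell^{1/4}\le1$.

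For \eqref{any}, the case $i=-k_0$ again goes into the remainder. Otherwise remove $\zeta_B$ by Lemma \ref{micro} at level $\min(i-1,0)$, and go up one level at a time.
\end{proof}

\subsection{The induction on scales}

\begin{prop}\label{ind}
One can choose $c_0=J(\rho)+o(1)$ and $c_1=J'(\rho)+o(1)$ so that $(\mathrm B_k)$ holds for all $-k_0<k\le n$ and all $\theta=O(\delta)$, and so that the following is true. For every local $F$ and $0\le k\le n$,
\begin{equation}\tag{$\mathrm A_k$}
F\equiv F_k:=a_k+\zeta(\phi_k)+P_k\qquad\text{at cost }M^2 .
\end{equation}
Here $F_k$ does not depend on $\theta$, and $P_k\in\cP_k(r_k^{-1})$ has no Wick components of degree $0$ or $1$. The function $\phi_k$ is supported within distance $\prec r_k$ of $0$, with $\sum|\phi_k|\prec1$ and $\sum_x|x\phi_k(x)|\prec r_k^{1/2}$. For $F=\jj$,
\begin{equation}\label{const}
a_k-c_0\prec M^2\lambda_kr_k^{-1},\qquad \textstyle\sum\phi_k-c_1\prec M^3\lambda_kr_k^{-1/2},\qquad \mu_2(P_k)\to\tfrac12J''(\rho).
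\end{equation}
Finally, let $k>k_1$, let $w$ have level at least $k$, and let $G$ be smooth of depth at least $k$. Then
\begin{equation}\label{ins}
\av w{F-F_k}G\equiv O_k(M^2\ell\,r_k^{-1})\qquad\text{at cost }M^4\ell,
\end{equation}
and the right side gains a factor $\e_k$ if $G=Z_k$. If $F$ is centered, then $\av w{F_k}=O_k(\lambda_k)$.
\end{prop}

\begin{proof}
We first run the induction for monomials without exponentials. Then $c_0$ and $\theta$ play no role, because $\jb$ is paired only with weights of sum zero. At stage $k$ we assume, for $F=\jj$, that
\begin{equation}\label{tol}
\textstyle|c_1-\sum\phi_i|\le r_i^{-1/2},\qquad 0\le i\le k .
\end{equation}
Step 5 arranges this and restores the exponentials. For $w$ of level at least $k$, the moment bound on $\phi_k$ gives $\av w{\zeta(\phi_k)}=(\sum\phi_k)\zeta(w)+O_k(r_k^{-1})$. So \eqref{tol} implies
\begin{equation}\label{small}
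\av w{\jj_k-c_0-c_1\zeta(0)}=O_k(r_k^{-1}),
\end{equation}
provided that $\sum w=0$ or $a_k-c_0\prec r_k^{-1}$.

\textit{Step 1: $(\mathrm A_0)$.} Write $F=\sum f_B\zeta_B$, and keep the terms with $|B|\le1$. To the others apply \eqref{first} with $r=\ell$, at cost $1$. By Lemma \ref{micro}, $f'-f'_\emptyset\equiv O_0(\ell^{-3/2})$. The products with $|B|\ge3$ are also $O_0(\ell^{-3/2})$. Move the Wick components of degree $0$ and $1$ into $a_0$ and $\phi_0$. This gives $(\mathrm A_0)$. Since $\mathbb E_{\rho+u}F=\sum f_Bu^{|B|}$, the numbers $a_0$, $\sum\phi_0$ and $\mu_2(P_0)$ are the first three Taylor coefficients of $u\mapsto\mathbb E_{\rho+u}F$, up to $o(1)$.

\textit{Step 2: $(\mathrm A_k)$ and $(\mathrm B_k)$ imply $(\mathrm A_{k+1})$.} By Lemma \ref{step}, at cost $M^2$,
\[
P_k\equiv S_{r_{k+1}^2}P_k+P',\qquad P'\in\cP_{k+1}(M^2\lambda_kr_k^{-1}).
\]
The first term is in $\cP_{k+1}(r_{k+1}^{-1})$ by \eqref{decay}. Move the components of $P'$ of degree $0$ and $1$ into $a_{k+1}$ and $\phi_{k+1}$. This gives $(\mathrm A_{k+1})$, with
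\begin{equation}\label{incr}
\begin{gathered}
a_{k+1}-a_k\prec M^2\lambda_kr_k^{-1},\qquad \textstyle\sum|\phi_{k+1}-\phi_k|\prec M^3\lambda_kr_k^{-1/2},\\
\mu_2(P_{k+1})-\mu_2(P_k)\prec M^3\lambda_k .
\end{gathered}
\end{equation}

\textit{Step 3: \eqref{ins}.} Let $k>k_1$. Assume $(\mathrm A_k)$, together with $(\mathrm B_i)$ and \eqref{ins} at the lower levels. Multiply a translate of $(\mathrm A_k)$ by $G$ and apply \eqref{prod}. The corrector $U$ involves only levels below $k$, and $UG$ still costs $M^2$. It remains to treat $U\cL G+\Gamma(U,G)$. By linearity we may suppose that $U$ is a multiple of one monomial $V$ and has cost one, and multiply by $M^2$ at the end. Note that $\delta r_k^{-1/2}=\e_kr_k^{-1}$.

Suppose that $V$ is smooth of depth $i>k_1$, so that $U=r_iV$. The terms of $U\cL G$ that contain $\jb$ have the form $\e_kr_k^{-1}r_i\av{w'}\jb VG'$. By \eqref{ins} and \eqref{small} \textit{at level $i$}, they are $\equiv O_i(M^2\ell\e_kr_k^{-1})$ at cost $M^4\ell\e_k$. By Lemma \ref{gen}, the remaining terms of $U\cL G+\Gamma(U,G)$ are monomials of depth at least $i$, with total coefficient
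\[
\prec r_i\big(r_k^{-2}+r_i^{-1/2}r_k^{-3/2}+\delta r_i^{-1}r_k^{-1}\big)\prec r_k^{-1}.
\]
In all other cases $U=\ell^2\Pi_i^{-1}V$, where $i$ is the depth of $V$. Then $U\cL G+\Gamma(U,G)$ consists of monomials of depth at least $\min(i,k)$, with total coefficient
\[
\prec\ell^2\Pi_i^{-1}(\e_kr_k^{-1}+r_k^{-3/2})\prec\ell\,\Pi_i^{-1}r_k^{-1},
\]
because $r_k\ge\ell^2$. In both cases \eqref{any} turns these terms into $O_k(\ell r_k^{-1})$ at cost $M^2\ell$. Averaging over translations proves \eqref{ins}. The gain for $G=Z_k$ follows from Lemma \ref{gen}(3).

\textit{Step 4: $(\mathrm B_k)$ for $k>k_1$.} Let $F$ be centered, and apply $\mathbb E_\rho$ to $(\mathrm A_k)$. We have $\mathbb E_\rho A^C\prec1$ and $\mathbb E_\rho\cL U=\delta\mathbb E_\rho L_1U$. By \eqref{size},
\[
a_k\prec r_k^{-1}+\delta M^2(r_k^{1/2}+\ell^2)\prec\lambda_k .
\]
Hence $\av w{F_k}=O_k(\lambda_k)$. Insert this, \eqref{small} and \eqref{ins} into Lemma \ref{gen}(1). Since $M^2\ell\e_k+M^2\ell r_k^{-1}\le\lambda_k$, the result is $O_k(\lambda_kr_k^{-2})$. The cost is $M^4\ell(\e_kr_k^{-1}+r_k^{-2})\le r_k^{-1}$. This is $(\mathrm B_k)$.

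\textit{Step 5: the constants.} Fix the cutoffs and the numbers of iterations independently of $c_1\in[J'(\rho)-1,J'(\rho)+1]$. Each $F_k$ is then produced by a fixed finite sequence of multilinear operations, whose coefficients are polynomial in $c_1$. So for $F=\jj$, the function $e_k(c_1)=c_1-\sum\phi_k$ is continuous.

By Step 1 there is an interval $I_0$ on which $|e_0|\le r_0^{-1/2}$, with the values $\pm r_0^{-1/2}$ taken at its two ends. Suppose that $I_k$ has the same property for $e_k$. On $I_k$ the induction reaches $(\mathrm A_{k+1})$, and $|e_{k+1}-e_k|\le\frac12r_k^{-1/2}$ by \eqref{incr}. The intermediate value theorem gives such an interval $I_{k+1}\subset I_k$. Take for $c_1$ a zero of $e_n$ in $I_n$, and let $c_0$ be the value of $a_n$ for $F=\jj$. Summing \eqref{incr} gives \eqref{const}, since $\lambda_kr_k^{-1/2}$ is decreasing.

Now \eqref{small} holds for all weights. Steps 3 and 4, with the same $F_k$, therefore apply to monomials with exponentials.
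\end{proof}

\subsection{Proof of the result}\label{top}

\begin{proof}[Proof of Proposition \ref{CH}]
Take $w=w_m$ and $\theta=2\delta\mu_2(P_m)/D$, where $P_m$ belongs to $F=\jj$. Then $Z=Z_m$ and $\theta/\delta\to\gamma$. Note that $\e_m=r_m^{-1/2}$, and that $\lambda_k\le2M^2\ell\e_k$ for $k\ge m$.

\textit{Step 1: the defect of $Z_m$.} Expand $(\cL-\Delta)Z_m/Z_m$ as in Lemma \ref{gen}. The terms $\theta h(\Delta w_m)$ cancel. The mean of the second-order term from $L_0$ is $\frac12\theta^2D\chi\sum w_m^2$, and the second-order term from $\Delta$ is $\frac12\theta^2D\zeta(w_m)^2$, both up to $O_m(\theta^2r_m^{-2})$. Thus
\[
(\cL-\Delta)Z_m=\theta^2\Big[\frac\delta\theta\av{w_m}\jb-\frac D2\wick{\zeta(w_m)^2}+r_m^{-1}\sum\av{w'}F+O_m(\e_mr_m^{-1})\Big]Z_m ,
\]
where the sum is finite and each $F$ is centered. Apply Proposition \ref{ind} with $G=Z_m$. By the choice of $\theta$, the contributions of $\jj_m$ and of the Wick square to $\mu_2$ cancel. Using \eqref{const} for $\mu_0$ and $\mu_1$, we obtain
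\begin{equation}\label{defect}
\theta^{-2}(\cL-\Delta)Z_m\equiv QZ_m,\qquad Q\in\cP_m(r_m^{-1}),\qquad \mu_p(Q)\prec\ell^2\e_mr_m^{p/2-1}\quad(p\le2),
\end{equation}
at cost $M^4\ell$. The term $Q$ is still too large, so we carry it up to level $n$.

\textit{Step 2: the two relevant directions.} For $P\in\cP_k(a)$ put $\nu_p(P)=r_k^{-p/2}\mu_p(P)$. By Lemma \ref{step} and \eqref{decay}, for $m\le k<n$ there is a polynomial $\cR P$ with $PZ_k\equiv(\cR P)Z_{k+1}$ at cost $M^2r_ka$, and
\begin{equation}\label{R}
\begin{gathered}
\nu_p(\cR P)-M^{-p/2}\nu_p(P)\prec M^2\lambda_ka,\\
\cR P\in\cP_{k+1}\Big(\sum_{p\le2}M^{-p/2}|\nu_p(P)|+M^{-3/2}a\Big).
\end{gathered}
\end{equation}
We construct $X^0_k,X^1_k\in\cP_k(1)$ such that $(\nu_p(X_k^{p'}))_{p,p'\le1}$ is the identity matrix. Start from $X^0_m=1$ and $X^1_m=r_m^{1/2}\zeta(w_m)$. By \eqref{R}, the polynomials $\cR X^0_k$ and $M^{1/2}\cR X^1_k$ lie in $\cP_{k+1}(1)$, and their matrix is the identity plus $o(1)$. Inverting it defines $X^0_{k+1}$ and $X^1_{k+1}$. By induction, for $p=0,1$,
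\begin{equation}\label{X}
X^p_kZ_k\equiv(\alpha'+\beta'X^1_m)Z_m\ \text{ at cost }M^2r_k,\qquad \alpha',\beta'\prec(r_k/r_m)^{1/2}.
\end{equation}

\textit{Step 3: decay of the defect.} Let $Q_m$ be $Q$ minus the multiples of $X^0_m,X^1_m$ that cancel $\nu_0$ and $\nu_1$. Obtain $Q_{k+1}$ from $\cR Q_k$ in the same way. We claim that
\[
Q_k\in\cP_k(r_m^{1/2}r_k^{-3/2}),\qquad \mu_2(Q_k)\prec\ell^2\e_m,
\]
and that the coefficients subtracted at level $k$ are $\prec\ell^2\e_mr_k^{-1}$. For $k=m$ this is \eqref{defect}. Given the claim at level $k$, the error in the first line of \eqref{R} is
\[
\prec M^4\ell\,\e_kr_m^{1/2}r_k^{-3/2}=M^5\ell\,\e_mr_{k+1}^{-1}.
\]
This bounds the next subtraction and the change in $\mu_2$. The second line of \eqref{R} then bounds $Q_{k+1}$, since $\ell^2\e_mr_{k+1}^{-1}=\ell^2\e_{k+1}\,r_m^{1/2}r_{k+1}^{-3/2}$. The claim follows.

\textit{Step 4: conclusion.} Replace the subtracted terms using \eqref{X}, and use $\nabla Z_m=[\theta\zeta(w_m)+O_m(\theta^2r_m^{-1})]Z_m$. We arrive at an identity
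\[
(\cL-\Delta)Z_m=\cL U+\alpha Z_m+\beta\nabla Z_m+E
\]
with constants $\alpha\prec\theta^2\ell^2\e_mr_m^{-1}\prec\ell^2N^{-7/4}$ and $\beta\prec\ell^2N^{-1}$. The largest part of $E$ is $\theta^2Q_nZ_n$, so $E\prec N^{-21/10}A^CZ_m$.

The corrector $U/\theta^2$ is a sum of pieces indexed by $m\le k\le n$. The $k$-th piece involves levels at most $k$, and costs at most $\ell^2(r_m/r_k)^{1/2}$. By \eqref{size},
\[
U\prec\ell^2N^{-3/10}A^CZ_m,\qquad \sum_{y,\sigma}\sup_h\frac{|\partial_{y,\sigma}U|}{A^CZ_m}\prec\ell^2N^{-3/4}.
\]
Choose $\kappa$ so small that $A^C\le\ell$ whenever $A\le N^\kappa$. Then $Y=Z_m-U$ satisfies (1) and (2). Since $\cL Y=LY-\delta c_0\theta Y-\delta c_1\nabla Y$, it satisfies (3) with
\[
v=\delta c_1+\beta,\quad c=\delta c_0+\alpha/\theta,\quad b_1=U/Y,\quad b_2=\beta b_1,\quad b_3=\alpha b_1+E/Y.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s3}

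The main task is to show that the height function stays regular enough for Proposition \ref{CH} to apply. Fix $T$, and consider times $t\le TN^2$. An event holds \textit{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$.

We make the initial configuration and the Poisson clocks periodic, with period $\lfloor N^4\rfloor$, leaving them unchanged on one period centered at $0$. Since the rates are bounded and local, w.o.p.\ this does not affect $h_t(x)$ for $|x|\le N^3$. The bounds \eqref{init} now hold for all $x,y$ with a larger constant, and union bounds over space involve polynomially many terms.

Let $t_*$ be the first time at which $A(\tau^xh_t)>N^\kappa$ for some $x$. For $t<t_*$, the field $W_t(x)=e^{-\theta ct}Y(\tau^xh_t)$ solves
\begin{equation}\label{lin}
\begin{split}
dW(x)={}&\big[(\Delta+v\nabla)W+\Delta(b_1W)+\nabla(b_2W)+b_3W\big](x)\,dt\\
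&+W_{t-}(x)\sum_{y,\sigma}\mathsf k_t(x;y,\sigma)\,d\mathcal M^{y,\sigma}_t .
\end{split}
\end{equation}
Here $\mathcal M^{y,\sigma}$ is the compensated counting process of a move, and $\mathsf k=\partial_{y,\sigma}\tau^xY/\tau^xY$. By Proposition \ref{CH}, $|\mathsf k|\le\delta\bar K(y-x)$ for a deterministic $\bar K$ with $\sum\bar K\le C$. After $t_*$ we set $b_1,b_2,b_3,\mathsf k$ to zero and continue $W$ by \eqref{lin}.

We regard \eqref{lin} as a \textit{linear} equation with given predictable coefficients. Its off-diagonal drift coefficients are nonnegative, and its jumps multiply by $1+O(\delta)$. Hence it preserves order. Let $\mathsf P_t=e^{t(\Delta+v\nabla)}$, whose kernel $\mathsf P_t(x,\cdot)$ has mean $x+vt$.

\begin{lem}\label{mom}
Let $V$ solve \eqref{lin} with $0\le V_0(x)\le e^{a|x|/N}$, and write $V_t=\mathsf P_tV_0+I_t$. For $p\ge4$ and $d=|x+vt-x'-vt'|\le4N$,
\begin{align*}
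\|V_t(x)\|_p&\le Ce^{a|x+vt|/N},\\
\|I_t(x)-I_{t'}(x')\|_p&\le Ce^{a|x+vt|/N}\big[(|t-t'|/N^2)^{1/4}+(d/N)^{1/2}+N^{-1/4}\big],
\end{align*}
where $C=C(a,p,T)$. The same holds conditionally for solutions started at a stopping time.
\end{lem}

\begin{proof}
The kernel $\mathsf P_t(x,y)$ has supremum $O((1+t)^{-1/2})$, and its differences of order $i$ have absolute sum $O((1+t)^{-i/2})$. Both bounds remain true with the weight $e^{2a|y-x-vt|/N}$. Let $f(t)=\sup_{s\le t}\sup_xe^{-a|x+vs|/N}\|V_s(x)\|_p$, which is finite because the coefficients are bounded.

Write \eqref{lin} in mild form and sum by parts. The terms with $b_1,b_2$ contribute at most $CN^{-0.28}f(t)$, and the term with $b_3$ at most $CN^{-0.03}f(t)$. By Young's inequality, the stochastic integral against a kernel $\varphi_s$ has bracket at most $C\delta^2\int\sum_y\varphi_s(y)^2V_s(y)^2\,ds$. The identification of clocks a period apart affects only exponentially small tails of the kernel. The Burkholder-Rosenthal inequality therefore gives
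\[
f(t)^2\le C+\frac CN\int_0^t\frac{f(s)^2}{\sqrt{1+t-s}}\,ds+o(1)f(t)^2 ,
\]
and the first bound follows from Gronwall's lemma. For the second, use the same estimates with the standard bound
\[
\int\sum_y\big(\mathsf P_{t-s}(x,y)-\mathsf P_{t'-s}(x',y)\big)^2ds\le C(1+|t-t'|^{1/2}+d),
\]
which again tolerates exponential weights. It controls the martingale and, by Cauchy-Schwarz, the term with $b_3$. The terms with $b_1,b_2$ are already $O(N^{-1/4})$.
\end{proof}

Since $p$ is arbitrary, chaining down to a polynomially fine grid gives the corresponding uniform bounds. In particular, the supremum of $|I|$ over $t\le sN^2$ and $|x+vt|\le N$ has $L^p$ norm $O(s^{1/8}+N^{-1/8})$.

\begin{lem}\label{lower}
For every $\kappa'>0$ and $x_0$, w.o.p.\ $W_t(x)\ge N^{-3\kappa'}W_0(x_0)$ for all $t\le TN^2$ and $|x+vt-x_0|\le3N$.
\end{lem}

\begin{proof}
We use Mueller's argument \cite{Mue91}. By \eqref{init}, there is $a=a(\kappa')$ with
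\begin{equation}\label{ratio}
W_0(x)\le N^{\kappa'}e^{a|x-y|/N}W_0(y)\qquad\text{for all }x,y.
\end{equation}
Let $\nu=\lceil\kappa''\log N\rceil$ with $\kappa''$ small. For $0\le i\le\nu$ put
\[
\Lambda_i(t)=\{x:|x+vt-x_0|\le(\nu+3-i)N\},\qquad u_i=4^{-i}\min_{\Lambda_0(0)}W_0 .
\]
By \eqref{ratio}, we can choose $\kappa''$ so that $u_\nu\ge N^{-3\kappa'}W_0(x_0)$. Let $t_0=0$, and let $t_{i+1}$ be the first time after $t_i$ at which $W_t<u_{i+1}$ somewhere on $\Lambda_{i+1}(t)$.

Jumps have relative size $O(\delta)$. So $W_{t_i}\ge u_i/2$ on $\Lambda_i(t_i)$, except possibly at its two extreme sites. Compare $W$ with $u_i/2$ times the solution $V$ started at time $t_i$ from the indicator of the remaining sites. During the next $2TN^2/\nu$ units of time, the heat flow of this indicator is at least $3/4$ on $\Lambda_{i+1}$. By Lemma \ref{mom} and a union bound over $O(\nu)$ intervals, $|I|\le1/4$ there with conditional probability at least $1-1/\nu$. On that event $t_{i+1}-t_i\ge2TN^2/\nu$.

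If $t_\nu\le TN^2$, then at least half of these $\nu$ events fail. This has probability at most $2^\nu\nu^{-\nu/2}$, which is smaller than any power of $N$.
\end{proof}

\begin{prop}[Regularity persists]\label{reg}
W.o.p., $t_*>TN^2$.
\end{prop}

\begin{proof}
W.o.p.\ no height changes by more than $\log^2N$ in a unit of time. It is therefore enough to fix an integer time $t$ and sites with $d=|x-x'|\le2N$, and to prove that w.o.p.\ on $\{t<t_*\}$,
\begin{equation}\label{goal}
|h_t(x)-h_t(x')|\le N^{\kappa/2}d^{1/2}.
\end{equation}
We may assume that $\kappa$ is so small that all the factors $A^C$ from Section \ref{s2} are at most $\ell$.

\textit{Short distances: $d\le2\sqrt N$.} We show that the left side of \eqref{goal} is $\prec d^{1/2}$. The height satisfies
\[
dh(x)=\big[(\Delta+\delta c_1\nabla)h(x)+\delta c_0+\delta\tau^x\jb\big]dt+d(\text{martingale}).
\]
Let $\varphi_s$ be the difference of the kernels of $e^{s(\Delta+\delta c_1\nabla)}$ started from $x$ and $x'$. Use the mild form over the last $\min(t,r_n^2)$ units of time, and stop all martingales at $t_*$. If $t\ge r_n^2$, then the initial term is $\prec N^\kappa dr_n^{-1/2}\le d^{1/2}$. Otherwise it is $\prec d^{1/2}$ by \eqref{init}. The martingale has bounded jumps and bracket at most $C\int\sum\varphi_s^2\,ds\prec d$, so it is $\prec d^{1/2}$ w.o.p.

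It remains to bound $\delta\int\av{\varphi_s}\jb(h_{t-s})\,ds$. The range $s\le r_0^2$ contributes $o(1)$. For $r_k^2\le s\le r_{k+1}^2$, the kernel $\varphi_s$ is a combination of weights of level $k$ with total coefficient $\prec(d/r_k)^{1/2}$. On this range insert $(\mathrm A_k)$ for $F=\jj$. By \eqref{small}, the terms other than $\cL U$ integrate to $\prec\ell^2(d/r_k)^{1/2}r_k$. By Dynkin's formula, the integral of $\av{\varphi_s}{\cL U}$ equals the integral of $\av{\Delta\varphi_s}U$, plus two boundary values of $\av{\varphi_s}U$, plus a martingale. The transport terms cancel exactly. By \eqref{size}, each of these is $\prec\ell^4(d/r_k)^{1/2}r_k$ w.o.p. After multiplication by $\delta$, the range contributes $\prec\ell^4\e_kd^{1/2}\le d^{1/2}$. There are boundedly many ranges.

\textit{Long distances: $d>2\sqrt N$.} Let $x_0=\lfloor x+vt\rfloor$. By \eqref{init}, \eqref{ratio} and Lemma \ref{mom}, w.o.p.
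\[
|W_t(x)-W_t(x')|\le N^{3\kappa'}(d/N)^{1/2}W_0(x_0).
\]
Together with Lemma \ref{lower} and Proposition \ref{CH}(1), this shows that the $w$-averages of $h_t$ around $x$ and $x'$ differ by at most $CN^{6\kappa'}d^{1/2}$. By the first case, these averages are within $\prec N^{1/4}$ of $h_t(x)$ and $h_t(x')$. Taking $\kappa'<\kappa/12$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\mathcal U^\delta(t,x)=W_{N^2t}(\lfloor Nx-vN^2t\rfloor)$. By the assumptions on $h_0$, the rescaled $\mathsf P_tW_0$ converges locally uniformly to the heat flow of $e^{\gamma H_0}$. By Lemma \ref{mom}, $\mathcal U^\delta$ is tight for local uniform convergence. Every limit point $\mathcal U$ is continuous, and its moments grow at most exponentially in $x$.

Let $\varphi\in C_c^\infty(\mathbb R)$, and test \eqref{lin} against $N^{-1}\varphi((x+vt)/N)$. The first-order transport terms cancel. After summation by parts, the terms with $b_1,b_2,b_3$ vanish in the limit. Hence
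\[
(\mathcal U_t,\varphi)-(e^{\gamma H_0},\varphi)-\frac D2\int_0^t(\mathcal U_s,\varphi'')\,ds
\]
is a martingale. We compute its bracket. By Proposition \ref{CH}(2), only the jumps of $Z$ contribute to $\mathsf k$ at leading order. By tightness, $W$ is asymptotically constant over distances $\sqrt N$. An exchange at distance $z$ changes the sum of the heights by $0$ or $\pm z$. So up to $o(1)$ in probability, the bracket before the limit is
\[
\frac{\theta^2}{N^2}\int_0^{N^2t}\sum_y\varphi\Big(\frac{y+vs}N\Big)^2W_s(y)^2\,F(\tau^y\eta_s)\,ds,\qquad F=\sum_zq(z)z^2(\eta(z)-\eta(0))^2 .
\]
Here $\mathbb E_\rho F=D\chi$. By $(\mathrm A_0)$ and Step 1 of its proof, before $t_*$ we have $F=D\chi+\cL U+o(1)$ uniformly, with $U\prec\ell^2$, if $\kappa$ is small enough. By Dynkin's formula and \eqref{size}, the average of $\cL U$ against any smooth macroscopic space-time test function tends to zero. Since $F$ is bounded and $\mathcal U^\delta$ is tight, we may replace $F$ by $D\chi$. The limiting bracket is therefore $\gamma^2D\chi\int_0^t(\mathcal U_s^2,\varphi^2)\,ds$. Lemma \ref{mom} supplies the uniform integrability needed for both limits.

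This is the martingale problem for \eqref{she}, which has a unique solution \cite[Proposition 4.11]{BG97}. That solution is strictly positive \cite{Mue91}, so $\log\mathcal U^\delta$ converges locally uniformly in law to $\gamma H$. Finally, Proposition \ref{reg} and Proposition \ref{CH}(1) show that w.o.p.\ $\log W_t(x)=\theta(h_t(x)-ct)+o(1)$, uniformly in $x$ and $t\le TN^2$. Since $\theta/\delta\to\gamma\ne0$, the theorem follows.
\end{proof}

\end{document}
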